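\documentclass[12pt, letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, mathtools, enumitem, xcolor}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}
\newcommand{\dfn}[1]{\textcolor{red}{\emph{#1}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Gbar}{\overline{\Gamma}}
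\newcommand{\eps}{\varepsilon}

\title[Any Order Will Do]{Any Order Will Do: An Invariance Principle and Lyapunov Gaps for Non-Stationary Matrix Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A \emph{non-stationary matrix product} is a product $T_n=g_n\cdots g_1$ of independent $d\times d$ matrices whose laws are taken, in any order, from a compact family. Gorodetski, Kleptsyn, and Monakov proved a central limit theorem for $\log\|T_n\|$ when $d=2$. They left open both its extension to higher dimensions and the simplicity of the Lyapunov spectrum. We settle the two problems by adapting Carpenter's analysis of the random billiard walk. Under strong irreducibility, unboundedness, and $2+\eps$ logarithmic moments, $\log\|T_n\|$ has variance of order $n$ and satisfies an almost sure invariance principle. Under Zariski density, all consecutive singular values separate exponentially fast. As an application, we prove dynamical localization for the Anderson model on a strip with bounded independent potentials that need not be identically distributed and may be Bernoulli.
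\end{abstract}

\maketitle

\section{Introduction}

\subsection{Non-Stationary Matrix Products}
An adversary writes down a bounded sequence $a_1,a_2,\dots$ in $\SL_3(\RR)$. At time $n$ we toss a coin and transform $\RR^3$ in one of two ways:
\begin{itemize}
\item on heads, we apply $a_n$;
\item on tails, we add a randomly chosen coordinate to another one, and then apply $a_n$.
\end{itemize}
Can the adversary keep two singular values of the resulting product close together, or prevent the logarithm of its norm from having Gaussian fluctuations?

In general, fix $d\geq2$ and let $G$ be the group of real $d\times d$ matrices of determinant $\pm1$. Throughout, $\Kc$ is a weakly compact set of probability measures on $G$ such that
\begin{equation}\label{eq: moment}
\sup_{\mu\in\Kc}\int(\log\|g\|)^\gamma\,\mathrm d\mu(g)<\infty\qquad\text{for some }\gamma>2.
\end{equation}
A \dfn{schedule} is an arbitrary sequence $\mu_1,\mu_2,\dots$ in $\Kc$. Given a schedule, we draw independent matrices $g_n\sim\mu_n$ and study the singular values $s_1\geq\cdots\geq s_d$ of $T_n:=g_n\cdots g_1$.

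\subsection{Background and Context}
For a constant schedule the theory is classical. Furstenberg \cite{F63} proved exponential growth. Guivarc'h and Raugi \cite{GR85} and Goldsheid and Margulis \cite{GM89} gave criteria for the singular values to grow at distinct rates. The central limit theorem is due to Tutubalin \cite{T65} and Le Page \cite{LP82}, and under optimal moments to Benoist and Quint \cite{BQ16}. This theory is built on a stationary measure on projective space, which a general schedule does not have.

For general schedules, Goldsheid \cite{G22} proved exponential growth, and Gorodetski and Kleptsyn \cite{GK22} proved a law of large numbers. Gorodetski, Kleptsyn, and Monakov \cite{GKM24} then obtained the central limit theorem in $\SL_2(\RR)$. They raise the problem of extending it to $\SL_d(\RR)$, and point out that a non-stationary version of simplicity of the Lyapunov spectrum is missing. Gaps between singular values are known when the randomness is absolutely continuous noise \cite{AFGQ23, BDQ25}. Hafouta \cite{H26} studies local limit theorems and Edgeworth expansions for inhomogeneous products. To our knowledge, for $d\geq3$ neither the central limit theorem nor the gaps have been derived from algebraic hypotheses alone.

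Our strategy comes from a different model. Carpenter \cite{C25} proved an invariance principle for the random billiard walk of Defant, Jiradilok, and Mossel \cite{DJM25}, a product of random reflections driven by an aperiodic cutting sequence. The idea is to prove every estimate uniformly over all windows of that sequence. Compactness turns an algebraic obstruction into a uniform bound on one window. A qualitative statement that the walk spreads out is then amplified to linear growth of the variance. The statistics of the sequence are used only to identify the limit. We carry out this plan with the finite Weyl group replaced by a noncompact linear group.

\subsection{Main Results}
For $\mu\in\Kc$, let $\Gamma_\mu$ be the group generated by $\{g^{-1}h: g,h\in\supp\mu\}$, and let $\Gbar_\mu$ be its Zariski closure in $G$. A group is \dfn{strongly irreducible} if it permutes no finite nonempty family of proper nonzero subspaces. A schedule \dfn{has window frequencies} if $\frac1n\sum_{m<n}\varphi(\mu_{m+1},\dots,\mu_{m+b})$ converges for every $b$ and every continuous $\varphi\colon\Kc^b\to\RR$.

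We first give the invariance principle. Its hypotheses follow from those of the law of large numbers in \cite{GK22}. In particular, we assume no contraction on projective space.

\begin{theorem}\label{thm: clt}
Suppose every $\Gamma_\mu$ is strongly irreducible and unbounded. There are $c,C,\delta>0$ such that the following holds for every schedule. The variance $\sigma_n^2$ of $X_n:=\log\|T_n\|-\EE\log\|T_n\|$ satisfies $cn\leq\sigma_n^2\leq Cn$ for $n\geq C$. On an extension of the probability space there is a standard Brownian motion $\mathsf B$ with
\[
X_n=\mathsf B(\sigma_n^2)+O(n^{1/2-\delta})\qquad\text{almost surely}.
\]
In particular, $X_n/\sigma_n\xrightarrow{\mathcal D}\mathcal N(0,1)$. If the schedule has window frequencies, then $\sigma_n^2/n\to\sigma^2>0$ and the trajectories $t\mapsto n^{-1/2}X_{\lfloor nt\rfloor}$ converge in distribution to $\sigma\mathsf B$.
\end{theorem}

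The next theorem extends the criteria of \cite{GR85, GM89} to all schedules.

\begin{theorem}\label{thm: gap}
\begin{enumerate}[label=(\alph*)]
\item Suppose every $\Gamma_\mu$ is strongly irreducible and $s_1/s_2$ is unbounded on every $\Gbar_\mu$. Then there is $c>0$ such that, for every schedule and for $j=1$,
\begin{equation}\label{eq: gap}
\liminf_{n\to\infty}\frac1n\log\frac{s_j(T_n)}{s_{j+1}(T_n)}\geq c\qquad\text{almost surely}.
\end{equation}
\item Suppose every $\Gbar_\mu$ contains $\SL_d(\RR)$. Then \eqref{eq: gap} holds for all $j<d$, and Theorem~\ref{thm: clt} holds with any $s_j(T_n)$ in place of $\|T_n\|$.
\end{enumerate}
\end{theorem}

In the opening example $\Gamma_\mu=\SL_3(\ZZ)$, so the answer to both questions is no.

For our application, let $\Sigma$ be a finite connected graph. The \dfn{Anderson model on a strip} is the operator $H=\Delta+v$ on $\ell^2(\ZZ\times\Sigma)$, where $\Delta$ is the adjacency operator of the Cartesian product and $v$ is a random potential.

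\begin{theorem}\label{thm: localization}
Suppose the values $v(x,a)$ are independent, lie in $[-M,M]$, and have variance at least $1/M$. There are $c,C>0$, depending only on $M$ and $\Sigma$, such that
\[
\EE\sup_{t\in\RR}\left|\left\langle\delta_{(x,a)},e^{-itH}\delta_{(y,b)}\right\rangle\right|\leq Ce^{-c|x-y|}
\]
for all $x,y\in\ZZ$ and $a,b\in\Sigma$. In particular, $H$ almost surely has pure point spectrum.
\end{theorem}

For instance, $v$ may be any bounded deterministic potential plus arbitrarily weak Bernoulli noise. Localization with singular laws is due to Klein, Lacroix, and Speis \cite{KLS90} for i.i.d.\ potentials on a strip, and to Gorodetski and Kleptsyn \cite{GK24} for non-stationary potentials when $\Sigma$ is a point.

\begin{remark}
It would not suffice to place our hypotheses on the group generated by $\supp\mu$. If $g_n=a_nk_na_{n-1}^{-1}$, with $a_n$ bounded and $k_n$ random rotations, that group can be Zariski dense while $T_n$ stays bounded.
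\end{remark}

\subsection{Roadmap}
In \cite{C25} the direction of the walk mixes exponentially fast. Under the hypotheses of Theorem~\ref{thm: clt}, the direction of $T_nx$ need not. In Section~\ref{sec: direction} we prove a substitute: the \emph{length} of $T_nx$ hardly depends on $x$. It follows that $\log\|T_n\|$ is almost a sum over independent blocks.

In Section~\ref{sec: growth} we show that the variance grows linearly. If $\log\|T_n\|$ never spread out, an entropy argument would produce a polynomial identity on one of the groups $\Gamma_\mu$, forcing it to be bounded. Two bootstraps then give the correct rate. Almost additivity and a variance bootstrap are also the basis of \cite{GKM24}; the new work lies in obtaining them in every dimension.

Section~\ref{sec: clt} deduces Theorem~\ref{thm: clt}. Section~\ref{sec: gap} applies the same entropy argument and bootstrap to $\log(s_1/s_2)$, which gives Theorem~\ref{thm: gap}. Section~\ref{sec: localization} proves Theorem~\ref{thm: localization}, and Section~\ref{sec: further} lists some questions.

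\section{Preliminaries and Background}

We write $T_{m,n}=T_{(m,n]}:=g_n\cdots g_{m+1}$ and $S_{m,n}:=(\supp\mu_n)\cdots(\supp\mu_{m+1})$. Constants $c,C>0$ may change from line to line but never depend on the schedule. A shifted schedule is again a schedule, so every estimate for $T_n$ also holds for $T_{m,m+n}$. We may assume $\gamma\leq4$, and we set $\theta:=1/2-1/\gamma>0$.

\subsection{Linear Groups}\label{sec: groups}
A reference for this material is \cite{BL85}. We write $\|A\|$ for the operator norm and $|A|$ for the Hilbert--Schmidt norm. The exterior powers of $g\in G$ satisfy $\|\wedge^jg\|=s_1\cdots s_j$, and the ratio of the top two singular values of $\wedge^jg$ is $s_j/s_{j+1}$. The image of $\Kc$ under $\wedge^j$ is again compact and satisfies \eqref{eq: moment}.

Suppose $\Gbar_\mu$ contains a connected group that acts irreducibly in a polynomial representation. Then $\Gamma_\mu$ acts strongly irreducibly in it. Indeed, the stabilizer of a finite family of subspaces is Zariski closed, and a connected group that permutes the family fixes each member. In particular, this applies to every $\wedge^j\RR^d$ in Theorem~\ref{thm: gap}(b).

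The following is a linear version of the escape lemma of Eskin, Mozes, and Oh \cite{EMO05}.

\begin{lemma}\label{lmm: escape}
For each $D$ there is $k$ with the following property. If a polynomial $\varphi$ of degree at most $D$ in the matrix entries vanishes on $S_{0,k}$, then there are $r\leq k$ and $u,v\in G$ such that $\varphi(vgu)=0$ for all $g\in\Gbar_{\mu_r}$.
\end{lemma}
\begin{proof}
Let $k$ be the dimension of the space of polynomials of degree at most $D$, and let $V_r$ be the proper subspace of those vanishing on $S_{0,r}$. For $g\in\supp\mu_r$, the map $\psi\mapsto\psi(g\,\cdot)$ injects $V_r$ into $V_{r-1}$. Hence $\dim V_r=\dim V_{r-1}$ for some $1\leq r\leq k$, and for this $r$ all these maps are bijections. It follows that $V_{r-1}$ is invariant under $\psi\mapsto\psi(g\,\cdot)$ for every $g\in\Gamma_{\mu_r}$. Pick $u\in S_{0,r-1}$ and $v\in S_{r-1,k}$. Since $\varphi(v\,\cdot)\in V_{r-1}$, we get $\varphi(vgu)=0$ on $\Gamma_{\mu_r}$, and therefore on its Zariski closure.
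\end{proof}

\subsection{Probability Theory}
Our compactness arguments use the portmanteau theorem in the following form.

\begin{lemma}\label{lmm: semicontinuity}
Let $Y$ be a compact metric space and let $F\subset G^k\times Y$ be closed (respectively, open). Then $(\mu_1\otimes\cdots\otimes\mu_k\otimes\delta_y)(F)$ is an upper (respectively, lower) semicontinuous function on $\Kc^k\times Y$.
\end{lemma}

Write $\|X\|_p$ for the $L^p$ norm of a random variable, and $\Qc(X,L):=\sup_a\Prob[a\leq X\leq a+L]$ for its \dfn{concentration function}. We use three classical results; see \cite{P95, HH80}.

\begin{theorem}\label{thm: classical}
Let $Y_1,Y_2,\dots$ be independent and let $M_q:=Y_1+\cdots+Y_q$.
\begin{enumerate}[label=(\roman*)]
\item (Marcinkiewicz--Zygmund) If the $Y_i$ are centered, then $\|M_q\|_p^2\leq C_p\sum\|Y_i\|_p^2$ for $p\geq2$, and $\|M_q\|_p^p\leq C_p\sum\|Y_i\|_p^p$ for $1<p\leq2$.
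\item (Kolmogorov--Rogozin) There is an absolute constant $C_0$ such that for $0<L\leq L'$,
\[
\Qc(M_q,L')\leq C_0\frac{L'}{L}\Big(\sum_{i\leq q}\big(1-\Qc(Y_i,L)\big)\Big)^{-1/2}.
\]
\item (Skorokhod) If the $Y_i$ are centered and in $L^\gamma$, then on an extended probability space $M_q=\mathsf B(\tau_1+\cdots+\tau_q)$ for all $q$. Here the $\tau_i\geq0$ are independent, $\EE\tau_i=\EE Y_i^2$, and $\EE\tau_i^{\gamma/2}\leq C_\gamma\EE|Y_i|^\gamma$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rmk: chaining}
If $\|Z_b-Z_a\|_\gamma\leq K\sqrt{b-a}$ for all $0\leq a<b\leq q$, then $\|\max_{a\leq q}|Z_a-Z_0|\|_\gamma\leq CK\sqrt q$. Indeed, the largest increment over a dyadic interval of length $2^r$ has norm at most $K(q/2^r)^{1/\gamma}2^{r/2}$, and we sum over $2^r\leq q$.
\end{remark}

\section{The Initial Direction Hardly Matters}\label{sec: direction}

In this section we assume only that every $\Gamma_\mu$ is strongly irreducible. For a unit vector $x$ and $l\leq m\leq n$, define the \dfn{loss} and the \dfn{defect} by
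\[
\ell_{m,n}(x):=\log\frac{\|T_{m,n}\|}{\|T_{m,n}x\|}\geq0,\qquad R_{l,m,n}:=\log\frac{\|T_{m,n}\|\,\|T_{l,m}\|}{\|T_{l,n}\|}\geq0.
\]

\begin{prop}\label{prop: loss}
Let $Z$ be either $\ell_{m,n}(x)$ or $R_{l,m,n}$. Uniformly in $l,m,n,x$ and the schedule:
\begin{enumerate}[label=(\roman*)]
\item $\Prob[Z>L]\to0$ as $L\to\infty$;
\item $\|Z\|_\gamma\leq C(n-m)^{1/\gamma}$;
\item if all $\mu\in\Kc$ are supported in one bounded set, then $\Prob[Z>L]\leq Ce^{-cL}$.
\end{enumerate}
\end{prop}

We prove (i) by compactness, and then show that it improves itself to (ii) and (iii).

\subsection{A Long Window Avoids Every Subspace}
The first lemma is the atom-dissolving principle of \cite{GK22}. We include a proof.

\begin{lemma}\label{lmm: avoid}
As $k\to\infty$, we have $\Prob[T_kx\in U]\to0$ uniformly over schedules, vectors $x\neq0$, and proper subspaces $U$.
\end{lemma}
\begin{proof}
Fix $0<j<d$. Let $b(k)$ be the supremum of $\Prob[T_kU=U']$ over schedules and $j$-dimensional subspaces $U,U'$. It is nonincreasing, and we first claim that it tends to $0$.

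Suppose instead that $b(k)>\eps$ for all $k$. Given $k$, choose a schedule and $U$ for which the functions $\nu_i(U'):=\Prob[T_iU=U']$ satisfy $\max\nu_k>\eps$. Since $\nu_i$ is an average of translates of $\nu_{i-1}$, we have $\max\nu_i>\eps$ for all $i\leq k$. The squared $\ell^2$ norm of $\nu_i$ is the probability that two independent copies of $T_iU$ agree. Thus, for independent $g,h\sim\mu_i$,
\[
\|\nu_{i-1}\|_{\ell^2}^2-\|\nu_i\|_{\ell^2}^2=\tfrac12\,\EE\|g\nu_{i-1}-h\nu_{i-1}\|_{\ell^2}^2.
\]
Choose $i\leq k$ for which this is at most $1/k$. The function $\nu_{i-1}$ exceeds $\eps/2$ at no more than $2/\eps$ points, so its values miss an open subinterval of $(\eps/2,\eps)$ of length $\eta=\eta(\eps)$. Let $F$ be the set of subspaces at which $\nu_{i-1}$ lies above this subinterval. Then $1\leq\#F\leq2/\eps$, and $gF\neq hF$ implies $\|g\nu_{i-1}-h\nu_{i-1}\|_{\ell^2}\geq\eta$. Hence $\Prob[gF=hF]\geq1-2/(k\eta^2)$.

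The nonempty sets of at most $2/\eps$ points in the Grassmannian form a compact space in the Hausdorff metric. Letting $k\to\infty$ and using Lemma~\ref{lmm: semicontinuity}, we find $\mu\in\Kc$ and such a set $F$ with $gF=hF$ for all $g,h\in\supp\mu$. This contradicts strong irreducibility and proves the claim.

Now let $a_j(k)$ be the supremum of $\Prob[T_kx\in U]$ over schedules, $x\neq0$, and $\dim U\leq j$. It is nonincreasing in $k$, and $a_0=0$. If $\dim U=j$ and $h,h'$ are independent copies of $T_{k,2k}$, then Cauchy--Schwarz gives
\[
\Prob[T_{2k}x\in U]^2\leq\Prob\left[T_kx\in h^{-1}U\cap h'^{-1}U\right]\leq b(k)+a_{j-1}(k).
\]
By induction on $j$, each $a_j(k)$ tends to $0$.
\end{proof}

Consequently, a long window placed between two matrices prevents cancellation.

\begin{lemma}\label{lmm: junction}
For each $\eps>0$ and each sufficiently large $k$, there is $L$ such that
\[
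\Prob\left[\left|\log\frac{\|AT_kB\|}{\|A\|\,\|B\|}\right|>L\right]\leq\eps
\]
for every schedule and all nonzero matrices $A,B$ of compatible sizes.
\end{lemma}
\begin{proof}
Top singular vectors of $A$ and $B$ give unit vectors $f,x$ for which the ratio lies between $|\langle f,T_kx\rangle|$ and $\|T_k\|$. The upper tail is controlled by \eqref{eq: moment}. For the lower tail, take $k$ so large that $\Prob[\langle f,T_kx\rangle=0]<\eps/2$ always holds. By Lemma~\ref{lmm: semicontinuity}, the tuples $(\mu_1,\dots,\mu_k,f,x)$ with $\Prob[|\langle f,T_kx\rangle|\leq e^{-L}]<\eps/2$ form an open set. These sets increase with $L$ and cover a compact space, so one of them is the whole space.
\end{proof}

\subsection{Proof of Proposition~\ref{prop: loss}}
Conditionally on $T_{l,m}$, we have $R_{l,m,n}\leq\ell_{m,n}(x)$, where $x$ is a top left singular vector of $T_{l,m}$. So it suffices to treat $\ell_{0,n}(x)$.

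Take $k$ and $L$ from Lemma~\ref{lmm: junction}. If $n\geq k$, then with probability at least $1-\eps$,
\[
\|T_nx\|\geq e^{-L}\|T_{k,n}\|\geq e^{-L}\|T_n\|/\|T_k\|.
\]
If $n<k$, then $\ell_{0,n}(x)\leq d\sum_{i\leq k}\log\|g_i\|$. Together with \eqref{eq: moment}, this proves (i).

For the rest we use the stopping argument of Hoffmann-J{\o}rgensen \cite{HJ74}. Given unit vectors $x,y$, set
\[
D_i:=\log\|T_iy\|-\log\|T_ix\|,\qquad D^*:=\max_{i\leq n}|D_i|,\qquad J:=d\max_{i\leq n}\log\|g_i\|.
\]
The increments of $D$ are at most $J$ in absolute value. Given the past at a stopping time $\tau$, the process $D_{\tau+i}-D_\tau$ has the same form as $D$, for a shifted schedule and new unit vectors.

Let $\eps:=2^{-\gamma-2}$. By (i), there is $L$ such that $\Prob[|D_n|>L]\leq\eps$ for all $n,x,y$ and all schedules. Stopping when $|D_i|$ first exceeds $2L$ gives $(1-\eps)\Prob[D^*>2L]\leq\eps$, so $\Prob[D^*>2L]\leq2\eps$. Next, stop when $|D_i|$ first exceeds $u$. At that time $|D_i|\leq u+J$, and therefore
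\[
\Prob[D^*>2u]\leq2\eps\,\Prob[D^*>u]+\Prob[J+2L>u].
\]
Integrating against $\gamma u^{\gamma-1}\,\mathrm du$, and noting that $D^*\leq nJ$ lies in $L^\gamma$, we obtain
\[
2^{-\gamma-1}\EE(D^*)^\gamma\leq\EE(J+2L)^\gamma\leq Cn.
\]
If $J$ is bounded by a constant $J_0$, repeated stopping instead gives $\Prob[D^*>r(2L+J_0)]\leq(2\eps)^r$ for all integers $r\geq1$. Finally, $\ell_{0,n}(x)\leq\frac12\log d+\max_yD_n$, where $y$ runs over the standard basis. This proves (ii) and (iii). \qed

\subsection{Almost Additivity}
From now on $\Phi:=\log s_1$. Under the hypothesis of Theorem~\ref{thm: gap}(b), we also allow $\Phi:=\log s_j=\log\|\wedge^j\cdot\|-\log\|\wedge^{j-1}\cdot\|$ for any $j$. In each case $\Phi(T_{l,n})-\Phi(T_{l,m})-\Phi(T_{m,n})$ is a difference of defects in strongly irreducible representations, so its absolute value obeys Proposition~\ref{prop: loss}. (Defects vanish in dimension one.)

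\begin{lemma}\label{lmm: blocks}
Cut an interval $I$ into consecutive blocks $I_1,\dots,I_q$ of length at most $b$, and let $\Ec:=\Phi(T_I)-\sum_i\Phi(T_{I_i})$. Then
\[
|\EE\,\Ec|\leq Cq\,b^{1/\gamma}\qquad\text{and}\qquad\|\Ec-\EE\,\Ec\|_\gamma\leq C\sqrt q\,b^{1/\gamma}.
\]
Moreover, there is $C_q$, independent of $b$, such that $\Prob[|\Ec|>C_q]\leq1/8$.
\end{lemma}
\begin{proof}
Merge adjacent blocks in pairs, and repeat until one block remains. This writes $\Ec$ as a sum of $q-1$ errors, so Proposition~\ref{prop: loss}(i) gives the last claim. Round $r$ contributes at most $2q/2^r$ errors. They depend on disjoint intervals, so they are independent, and each has $L^\gamma$ norm at most $C(2^rb)^{1/\gamma}$. Their sum has mean $O(q2^{-r}(2^rb)^{1/\gamma})$. By Theorem~\ref{thm: classical}(i), its centered norm is $O(\sqrt{q2^{-r}}(2^rb)^{1/\gamma})$. Both bounds are summable in $r$ because $\gamma>2$.
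\end{proof}

Taking $b=1$ and applying Theorem~\ref{thm: classical}(i) once more gives
\begin{equation}\label{eq: upper}
\|\Phi(T_{m,n})-\EE\Phi(T_{m,n})\|_\gamma\leq C\sqrt{n-m}.
\end{equation}

\section{The Growth Rate of the Variance}\label{sec: growth}

In this section and the next, we assume the hypotheses of Theorem~\ref{thm: clt} or of Theorem~\ref{thm: gap}(b). Nothing so far rules out that the fluctuations of $\Phi(T_n)$ telescope, and we now exclude this.

\begin{prop}\label{prop: variance}
We have $\Var\Phi(T_n)\geq cn$ for all $n\geq C$.
\end{prop}

\subsection{Bounded Fluctuations Force an Identity}
An inequality between two norms does not pass to a Zariski closure, but an identity does. To convert one into the other, we weight the law of the product by each of the two norms, in the manner of Kusuoka \cite{K89}. If the norms are comparable, the two weighted laws must eventually make the same predictions, as in the theorem of Blackwell and Dubins \cite{BD62}. These predictions are polynomials of bounded degree.

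\begin{lemma}\label{lmm: rigidity}
Let $\rho_1,\rho_2$ be exterior powers of the standard representation, with $\rho_1$ irreducible under every $\Gamma_\mu$. Let $\alpha\in\{1,2\}$ and $\Psi(g):=\alpha\log\|\rho_1(g)\|-\log\|\rho_2(g)\|$. Suppose that for some schedule and some $L$, one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $\rho_2$ is irreducible under every $\Gamma_\mu$, and $\Psi$ has oscillation at most $L$ on each $S_{m,n}$;
\item $|\Psi|\leq L$ on each $S_{m,n}$.
\end{enumerate}
Then $\Psi$ is bounded above on $\Gbar_\mu$ for some $\mu\in\Kc$.
\end{lemma}
\begin{proof}
Constants in this proof may depend on $L$. Set $(\alpha_1,\alpha_2):=(\alpha,1)$ and $N_i(g):=|\rho_i(g)|^{2\alpha_i}$, so that $\log(N_1/N_2)=2\Psi+O(1)$. Take $k$ from Lemma~\ref{lmm: escape} with $D=4d$. Let $\widetilde\EE$ denote expectation after each $\mu_n$ is replaced by the probability measure proportional to $e^{-\|g\|}\mu_n$. The supports are unchanged. Continuous functions of polynomial growth now have finite expectations, which depend continuously on the $\mu_n$.

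\emph{Step 1: no cancellation on average.} We claim that for $i=1,2$,
\begin{equation}\label{eq: quasi}
\widetilde\EE N_i(vT_{m,m+k}u)\geq c\,N_i(v)N_i(u)\qquad\text{for all }u\in S_{0,m},\ v\in S_{m+k,n}.
\end{equation}
Suppose $\rho_i$ is irreducible under every $\Gamma_\mu$, and let $|A|=|B|=1$. By Lemma~\ref{lmm: escape} and irreducibility, $|A\rho_i(\cdot)B|^{2\alpha_i}$ cannot vanish on $S_{0,k}$ for any schedule. By compactness its expectation is bounded below, which gives \eqref{eq: quasi}. The remaining case is $i=2$ in (b). There $N_1$ and $N_2$ are comparable on every $S_{m,n}$, so the claim follows from the case $i=1$.

\emph{Step 2: two laws with the same prediction.} Let $n$ be a multiple of $k$. Let $P_i$ be the law of $(g_1,\dots,g_n)$ whose density under $\widetilde\EE$ is proportional to $N_i(T_n)$. By hypothesis $\log(\mathrm dP_1/\mathrm dP_2)$ has bounded oscillation, so the relative entropy of $P_1$ with respect to $P_2$ is at most $C$. By the chain rule, there are a window $(m,m+k]$ and a past $(g_1,\dots,g_m)$, with product $u\in S_{0,m}$, for which the two conditional laws of the window have relative entropy at most $Ck/n$.

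The densities of these conditional laws depend only on $h=T_{m,m+k}$. They equal
\[
p_i(h)=\frac{\widetilde\EE N_i(T_{m+k,n}hu)}{\widetilde\EE N_i(T_{m,n}u)}=\int|A\rho_i(h)B_i|^{2\alpha_i}\,\mathrm d\pi_i(A),
\]
where $B_i:=\rho_i(u)/|\rho_i(u)|$ and $\pi_i$ is a measure on the sphere $\{|A|=1\}$. Its total mass is $N_i(u)\widetilde\EE N_i(T_{m+k,n})/\widetilde\EE N_i(T_{m,n}u)$, which is at most $1/c$ by \eqref{eq: quasi}. Pinsker's inequality gives $\widetilde\EE|p_1(h)-p_2(h)|\leq C\sqrt{k/n}$.

The data $(\mu_{m+1},\dots,\mu_{m+k},B_1,B_2,\pi_1,\pi_2)$ range over a compact space. Let $n\to\infty$ along a subsequence on which they converge. We obtain $k$ measures in $\Kc$ and polynomials $p_1,p_2$ of the above form that agree on the product of their supports. Both have expectation $1$, so $\pi_1\neq0$.

\emph{Step 3: passing to a group.} Lemma~\ref{lmm: escape} gives $\mu\in\Kc$ and $u,v\in G$ such that
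\[
p_1(vgu)=p_2(vgu)\leq C\|\rho_2(g)\|^2\qquad\text{for all }g\in\Gbar_\mu.
\]
By Jensen's inequality, $p_1(h)\geq c|A_0\rho_1(h)B_1|^{2\alpha}$ with $A_0:=(\int A^\top A\,\mathrm d\pi_1)^{1/2}\neq0$. Hence there are nonzero vectors $f,x$ with $|\langle f,\rho_1(g)x\rangle|^\alpha\leq C\|\rho_2(g)\|$ on $\Gbar_\mu$. By irreducibility, we can choose finitely many $g',g''\in\Gamma_\mu$ such that the vectors $\rho_1(g')^\top f$ span the representation, and so do the vectors $\rho_1(g'')x$. Replacing $g$ by $g'gg''$ yields $\|\rho_1(g)\|^\alpha\leq C\|\rho_2(g)\|$ on $\Gbar_\mu$.
\end{proof}

\subsection{The Product Spreads Out}
Lemma~\ref{lmm: rigidity} provides large fluctuations, but perhaps only with tiny probability. We now wait for one to occur.

\begin{lemma}\label{lmm: spread}
For each $L$ there is $n$ such that $\Qc(\Phi(T_n),L)\leq3/4$ for every schedule.
\end{lemma}
\begin{proof}
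Let $\eps:=1/20$. Applying Lemma~\ref{lmm: junction} to the exterior powers that define $\Phi$, we get $k$ and $L_0$ such that
\begin{equation}\label{eq: junction}
\Prob\big[|\Phi(vT_{m,m+k}u)-\Phi(v)-\Phi(u)|>L_0\big]\leq\eps\qquad\text{for all }u,v\in G.
\end{equation}
Let $(g_i')$ be an independent copy of $(g_i)$, with products $T'_I$. Call an interval $I$ \dfn{active} if $|\Phi(T_I)-\Phi(T'_I)|>L+4L_0$. Every schedule has an interval that is active with positive probability. Otherwise Lemma~\ref{lmm: rigidity}(a) would apply to $\Psi=\Phi$ (or to $\Psi=-\Phi$ if $\Phi=\log s_d$), whereas this function is unbounded above on every $\Gbar_\mu$.

The schedules for which some $I\subset(0,N]$ is active with probability greater than $1/N$ form an open subset of $\Kc^{\mathbb N}$, by Lemma~\ref{lmm: semicontinuity}. These sets increase with $N$ and cover a compact space, so a single $N$ works for all schedules.

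Choose $q$ with $(1-1/N)^q\leq\eps$, and let $n:=q(N+2k)$. Cut $(0,n]$ into $q$ stretches of length $N+2k$. Within the middle $N$ steps of the $i$-th stretch, fix an interval $I_i$ that is active with probability greater than $1/N$. If some $I_i$ is active, let $I$ be the first, and exchange $g$ and $g'$ on $I$. Being active is symmetric in $g$ and $g'$, so this operation preserves the joint law. The resulting product $\widehat T_n$ therefore has the same law as $T_n$.

Let $h$ and $h'$ be the products over the $k$ steps just before and just after $I$, and write
\[
T_n=vh'T_Ihu,\qquad\widehat T_n=vh'T'_Ihu.
\]
These $2k$ steps play no role in the choice of $I$, so we may apply \eqref{eq: junction} to $h$ and to $h'$ in both products. Outside an event of probability $5\eps$, the interval $I$ exists and $|\Phi(T_n)-\Phi(\widehat T_n)|>L$. Hence $2\Qc(\Phi(T_n),L)-1\leq5\eps=1/4$.
\end{proof}

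\begin{proof}[Proof of Proposition~\ref{prop: variance}]
We bootstrap twice, first in probability and then in $L^2$. Call a pair $(n,L)$ \dfn{spread} if $\Qc(\Phi(T_n),L)\leq3/4$ for every schedule. Fix $q$ so large that $\kappa:=\sqrt q/(8C_0)>q^{1/\gamma}$, and take $C_q$ from Lemma~\ref{lmm: blocks}.

Suppose $(n,L)$ is spread and $L\geq2C_q$. Cut $(0,qn]$ into $q$ blocks $I_i$ of length $n$. Theorem~\ref{thm: classical}(ii) gives $\Qc(\sum_i\Phi(T_{I_i}),2\kappa L)\leq1/2$. By Lemma~\ref{lmm: blocks},
\[
\Qc(\Phi(T_{qn}),2\kappa L-2C_q)\leq1/2+1/8,
\]
so $(qn,\kappa L)$ is spread. Lemma~\ref{lmm: spread} provides a starting pair $(n_0,2C_q)$. For $b=q^rn_0$, Chebyshev's inequality now gives $\Var\Phi(T_b)\geq c\kappa^{2r}$, with $c$ independent of $r$.

Finally, let $n\geq b$ and cut $(0,n]$ into blocks of length $b$, the last possibly shorter. By Lemma~\ref{lmm: blocks},
\[
\sqrt{\Var\Phi(T_n)}\geq\sqrt{\lfloor n/b\rfloor}\left(c\kappa^r-C(q^rn_0)^{1/\gamma}\right).
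\]
Since $\kappa>q^{1/\gamma}$, the second factor is positive for some fixed $r$.
\end{proof}

\section{Proof of Theorem~\ref{thm: clt}}\label{sec: clt}

Let $X_n:=\Phi(T_n)-\EE\Phi(T_n)$ and $\sigma_n^2:=\Var X_n$. Working with $\Phi$ also proves the second assertion of Theorem~\ref{thm: gap}(b). The bounds on $\sigma_n^2$ are \eqref{eq: upper} and Proposition~\ref{prop: variance}.

\subsection{The Approximation by Independent Blocks}
As in \cite{C25}, we use blocks of growing length. Let $Y_i$ be the centered value of $\Phi(T_{(i-1)^2,i^2})$, so that $\|Y_i\|_\gamma\leq C\sqrt i$. Set $M_q:=Y_1+\cdots+Y_q$. For $a<b\leq q$, Lemma~\ref{lmm: blocks} on $(a^2,b^2]$ and Proposition~\ref{prop: loss}(ii) at the cut $a^2$ give
\[
\|(X_{b^2}-M_b)-(X_{a^2}-M_a)\|_\gamma\leq C\sqrt{b-a}\;q^{1/\gamma}.
\]
Similarly, \eqref{eq: upper} and Proposition~\ref{prop: loss}(ii) give $\|X_n-X_m\|_\gamma\leq C\sqrt{n-m}$. By Remark~\ref{rmk: chaining}, the oscillation of $X$ within any one of the first $q$ blocks has norm $O(\sqrt q)$, so the largest of these oscillations has norm $O(q^{1/2+1/\gamma})$. Applying the same remark to $X_{a^2}-M_a$, we conclude that
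\begin{equation}\label{eq: approximation}
\Big\|\max_{n\leq q^2}\big|X_n-M_{\lfloor\sqrt n\rfloor}\big|\Big\|_\gamma\leq Cq^{1-\theta}.
\end{equation}

From now on let $q:=\lfloor\sqrt n\rfloor$. By \eqref{eq: approximation} we have $|\sigma_n^2-\Var M_q|\leq Cq^{2-\theta}$. The Borel--Cantelli lemma along powers of two also gives $X_n-M_q=O(q^{1-\theta/2})$ almost surely.

Write $M_q=\mathsf B(\tau_1+\cdots+\tau_q)$ as in Theorem~\ref{thm: classical}(iii). By Doob's inequality and Theorem~\ref{thm: classical}(i),
\[
\Big\|\max_{a\leq q}\Big|\sum_{i\leq a}(\tau_i-\EE\tau_i)\Big|\Big\|_{\gamma/2}\leq C\Big(\sum_{i\leq q}i^{\gamma/2}\Big)^{2/\gamma}\leq Cq^{2-2\theta}.
\]
Hence $\tau_1+\cdots+\tau_q=\sigma_n^2+O(q^{2-\theta})$ almost surely. By the reflection principle and Borel--Cantelli, moving the time $\sigma_n^2$ by this amount changes $\mathsf B$ by $O(q^{1-\theta/2}\log q)$. This proves the invariance principle with $\delta=\theta/5$. The central limit theorem follows because $\sigma_n^2\geq cn$.

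\subsection{Convergence of the Variance}
Suppose the schedule has window frequencies. By \eqref{eq: moment}, the function $\varphi_b(\mu_1,\dots,\mu_b):=\Var\Phi(T_b)$ is continuous on $\Kc^b$. For $n\geq b$, cut $(0,n]$ at the points of one residue class modulo $b$. By Lemma~\ref{lmm: blocks} and \eqref{eq: upper}, the sum of the variances of the blocks is $\sigma_n^2+O(nb^{-\theta})$. Averaging over the residue classes gives
\[
\frac{\sigma_n^2}{n}=\frac1{bn}\sum_{m<n}\varphi_b(\mu_{m+1},\dots,\mu_{m+b})+O(b^{-\theta})+O(b/n).
\]
Letting $n\to\infty$ and then $b\to\infty$ shows that $\sigma_n^2/n$ converges. The limit is positive by Proposition~\ref{prop: variance}. Convergence of the trajectories now follows from the invariance principle, Brownian scaling, and continuity of Brownian paths. \qed

\section{Proof of Theorem~\ref{thm: gap}}\label{sec: gap}

By Section~\ref{sec: groups}, the gaps in (b) follow by applying (a) to each $\wedge^j$. So assume the hypotheses of (a), and set
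\[
\Psi(g):=\log\frac{s_1(g)}{s_2(g)}=2\log\|g\|-\log\|\wedge^2g\|\geq0.
\]
We make no assumption on $\wedge^2$, since submultiplicativity of its norm already points in the direction we need.

\subsection{Opening the Gap}

\begin{lemma}\label{lmm: open}
For each $L$ there is $n$ such that $\Prob[\Psi(T_n)\geq L]\geq3/4$ for every schedule.
\end{lemma}
\begin{proof}
Let $\eps:=1/20$. By Lemma~\ref{lmm: junction} and submultiplicativity, there are $k$ and $L_0$ such that, for all $u,v\in G$,
\[
\Prob\big[\Psi(vT_{m,m+k}u)<\Psi(v)+\Psi(u)-L_0\big]\leq\eps.
\]
This time, call $I$ active if $\Psi(T_I)>L+2L_0$. By Lemma~\ref{lmm: rigidity}(b), every schedule has an interval that is active with positive probability. Choose $N,q,n$ and $I_1,\dots,I_q$ as in Lemma~\ref{lmm: spread}, and write $T_n=vh'T_Ihu$ around the first active interval $I$. Outside an event of probability $3\eps$, this interval exists and $\Psi(T_n)\geq\Psi(T_I)-2L_0>L$.
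\end{proof}

\subsection{Bootstrapping to Linear Growth}
Fix $q>16$ so large that, among $q$ independent events of probability at least $3/4$, at least half occur with probability at least $7/8$. Suppose $(n,L)$ satisfies the conclusion of Lemma~\ref{lmm: open} and $L\geq C_q$. Cut $(0,qn]$ into $q$ blocks $I_i$ of length $n$, and apply Lemma~\ref{lmm: blocks} with $\Phi=\log s_1$. With probability at least $3/4$,
\[
\Psi(T_{qn})\geq\sum_i\Psi(T_{I_i})+2\Ec\geq qL/2-2C_q\geq qL/4.
\]
Iterating, we get $\EE\Psi(T_b)\geq c(q/4)^r$ for $b=q^rn$. Since $q/4>q^{1/\gamma}$, we may fix $b$ such that $\EE\Psi(T_b)$ exceeds any prescribed multiple of $b^{1/\gamma}$ for every schedule.

Now let $n$ be arbitrary, and cut $(0,n]$ into blocks $I_i$ of length $b$, the last possibly shorter. Then
\begin{equation}\label{eq: Z}
\Psi(T_n)\geq Z_n:=2\log\|T_n\|-\sum_i\log\|\wedge^2T_{I_i}\|.
\end{equation}
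By Lemma~\ref{lmm: blocks} and the choice of $b$,
\[
\EE Z_n\geq\sum_i\EE\Psi(T_{I_i})-C\lceil n/b\rceil b^{1/\gamma}\geq2cn\qquad\text{for }n\geq b.
\]
On the other hand, $\|Z_n-\EE Z_n\|_\gamma\leq C\sqrt n$ by \eqref{eq: upper} and Theorem~\ref{thm: classical}(i). Thus $\Prob[\Psi(T_n)<cn]\leq Cn^{-\gamma/2}$, which is summable. This proves Theorem~\ref{thm: gap}. \qed

\subsection{Exponential Estimates}
For the application we need sharper probability bounds, which hold when the factors are bounded.

\begin{prop}\label{prop: exponential}
Assume the hypotheses of Theorem~\ref{thm: gap}(a), and that all $\mu\in\Kc$ are supported in one bounded set. There is $c_*>0$ such that, for each $\eta>0$ and all unit vectors $f,x$,
\[
\Psi(T_n)\geq c_*n\qquad\text{and}\qquad|\langle f,T_nx\rangle|\geq e^{-\eta n}\|T_n\|
\]
with probability at least $1-C_\eta e^{-c_\eta n}$.
\end{prop}
\begin{proof}
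By Proposition~\ref{prop: loss}(iii),
\[
\EE\big[\log\|T_nx\|\mid g_1,\dots,g_i\big]=\log\|T_ix\|+\EE\log\|T_{i,n}\|+O(1).
\]
This martingale therefore has bounded increments. Azuma's inequality and Proposition~\ref{prop: loss}(iii) show that a linear deviation of $\log\|T_n\|$ from its mean is exponentially unlikely. The same holds for the sum of independent bounded terms in \eqref{eq: Z}, which proves the first bound.

For the second, we may assume $\eta<c_*$. The group attached to the transpose of $\mu$ is the transpose of a conjugate of $\Gamma_\mu$, so it is strongly irreducible. Hence Proposition~\ref{prop: loss}(iii) shows that $\|T_nx\|$ and $\|T_n^\top f\|$ both exceed $e^{-\eta n/3}s_1$, outside an event of exponentially small probability. Let $y$ and $z$ be top right and left singular vectors of $T_n$. We have $\|T_nx\|\leq s_1|\langle y,x\rangle|+s_2$, and likewise for $f$ and $z$. For large $n$ it follows that
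\[
\frac{|\langle f,T_nx\rangle|}{s_1}\geq|\langle f,z\rangle\langle y,x\rangle|-\frac{s_2}{s_1}\geq\left(e^{-\eta n/3}-e^{-c_*n}\right)^2-e^{-c_*n}\geq e^{-\eta n}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm: localization}}\label{sec: localization}

Let $W:=\#\Sigma$, and regard a function on the strip as a sequence $\psi(x)\in\RR^W$. Then $(H\psi)(x)=\psi(x+1)+\psi(x-1)+V_x\psi(x)$, where $V_x$ is the adjacency matrix of $\Sigma$ plus the diagonal matrix $v(x,\cdot)$. We have $\|H\|\leq M_0:=M+W+2$, and we consider energies $|E|\leq M_0+1$. For a solution of $H\psi=E\psi$, the \dfn{transfer matrix}
\[
g_x:=\begin{pmatrix}E-V_x&-I\\I&0\end{pmatrix}\in\Sp_{2W}(\RR)
\]
sends $(\psi(x),\psi(x-1))$ to $(\psi(x+1),\psi(x))$.

\subsection{Three Steps Generate the Symplectic Group}
Let $\Kc$ be the set of laws of $g_3g_2g_1$, as $E$ and the $3W$ single-site laws range over all allowed choices. It is a continuous image of a compact set. For i.i.d.\ potentials, a result like the next one is due to Goldsheid \cite{G95}.

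\begin{lemma}\label{lmm: symplectic}
For every $\mu\in\Kc$ we have $\Gbar_\mu=\Sp_{2W}(\RR)$.
\end{lemma}
\begin{proof}
Let $\omega$ be the symplectic form. The \dfn{transvections} along a vector $w$ are the maps $z\mapsto z+t\omega(w,z)w$ with $t\in\RR$. A Zariski closed group that contains a nontrivial one contains its powers, and hence all of them.

Fix a potential in the support. Changing $v(i,a)$ to another value in its support multiplies $g_i$ on the left by a nontrivial transvection along $(e_a,0)$. Taking $i=1,2,3$, we see that $\Gamma:=g_1\Gbar_\mu g_1^{-1}$ contains all transvections along
\[
p_a:=(e_a,0),\qquad q_a:=-g_2^{-1}p_a=(0,e_a),\qquad r_a:=-g_2^{-1}g_3^{-1}p_a=(e_a,(E-V_2)e_a).
\]
Join two of these vectors if they are not $\omega$-orthogonal. Then $q_a$ is joined to $p_a$ and $r_a$, and $r_a$ is joined to $p_b$ whenever $a$ and $b$ are adjacent in $\Sigma$. So the resulting graph is connected.

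Let $\mathcal T$ be the set of vectors all of whose transvections lie in $\Gamma$. It is a closed $\Gamma$-invariant cone. Suppose a subspace $U\subset\mathcal T$ is not $\omega$-orthogonal to some $w\in\mathcal T$. The vectors $z+t\omega(w,z)w$ with $z\in U$ are dense in $U+\RR w$, so $U+\RR w\subset\mathcal T$. Adding our vectors one at a time along the graph gives $\mathcal T=\RR^{2W}$. Since transvections generate $\Sp_{2W}(\RR)$, we are done.
\end{proof}

Let $\rho$ be the restriction of $\wedge^W$ to the span of the $\Sp_{2W}(\RR)$-orbit of $e:=p_1\wedge\cdots\wedge p_W$. This representation is irreducible. The top two singular values of $\rho(g)$ are $s_1\cdots s_W$ and $s_1\cdots s_{W-1}s_W^{-1}$; see \cite[Part A, Chapter IV]{BL85}. By Lemma~\ref{lmm: symplectic}, Propositions~\ref{prop: loss}(iii) and~\ref{prop: exponential} apply to the image of $\Kc$ under $\rho$. Their conclusions extend to intervals whose length is not a multiple of three: the one or two leftover factors change losses and $\Psi$ by $O(1)$, and after conditioning they can be absorbed into $f$.

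\subsection{Estimates at a Fixed Energy}
For an interval $\Lambda\subset\ZZ$, let $H_\Lambda$ be the restriction of $H$ to $\Lambda\times\Sigma$. Write $G_\Lambda(x,y)$ for the $W\times W$ blocks of $(H_\Lambda-E)^{-1}$.

\begin{lemma}\label{lmm: fixed energy}
There is $c_0>0$ such that, for each $\eps>0$, each $E$, and each $\Lambda=(m,m+n]$,
\[
\|G_\Lambda(m+1,m+n)\|\leq e^{-c_0n}\qquad\text{and}\qquad\dist(E,\spec H_\Lambda)\geq e^{-\eps n}
\]
with probability at least $1-C_\eps e^{-c_\eps n}$.
\end{lemma}
\begin{proof}
Let $P(E)$ be the upper left block of $T_\Lambda$, so that $\det P(E)=\langle e,\rho(T_\Lambda)e\rangle$. A solution with $\psi(m)=0$ has $\psi(m+n+1)=P(E)\psi(m+1)$. Hence $E\in\spec H_\Lambda$ exactly when $\det P(E)=0$, and otherwise $G_\Lambda(m+1,m+n)=-P(E)^{-1}$.

Let $\eta:=\min(c_*/4,\eps/3)$. Outside an event of exponentially small probability,
\[
s_W(T_\Lambda)\geq e^{c_*n/2},\qquad|\det P(E)|\geq e^{-\eta n}\|\rho(T_\Lambda)\|,
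\]
and all $O(n^3)$ defects of $\rho$ within $\Lambda$ are at most $\eta n$. Then
\[
\|P(E)^{-1}\|=\frac{\|\wedge^{W-1}P(E)\|}{|\det P(E)|}\leq\frac{e^{\eta n}}{s_W(T_\Lambda)}\leq e^{-c_*n/4}.
\]

Now let $|E'-E|\leq e^{-3\eta n}$. Passing from $E$ to $E'$ replaces each $\rho(g_x)$ by $(I+Y_x)\rho(g_x)$, with $\|Y_x\|\leq Ce^{-3\eta n}$. Expand the product. A term containing $r$ of the $Y_x$ cuts $\Lambda$ at $r$ places, and each cut costs at most $e^{\eta n}$ by the bound on defects. Therefore, for large $n$,
\[
|\det P(E')-\det P(E)|\leq\left((1+Ce^{-2\eta n})^n-1\right)\|\rho(T_\Lambda)\|<|\det P(E)|.
\]
So $E'\notin\spec H_\Lambda$.
\end{proof}

\subsection{All Energies at Once}
We finish with the Fubini argument of \cite{ETV10, Ch14}. We may assume that $n:=\lfloor|x-y|/3\rfloor$ is large. Let $\Lambda_x:=[x-n,x+n]$, and define $\Lambda_y$ likewise. The resolvent identity gives
\[
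G_{\Lambda_x}(x,x+n)=-G_{\Lambda_x}(x,x)\,G_{(x,x+n]}(x+1,x+n),
\]
and there is a similar formula on the left. By Lemma~\ref{lmm: fixed energy} with $\eps=c_0/6$, for each $E$ the bounds
\begin{equation}\label{eq: good}
\|G_{\Lambda_x}(x,x\pm n)\|\leq e^{-c_0n/2}
\end{equation}
fail with probability at most $Ce^{-8c_1n}$, for some $c_1>0$. By Fubini's theorem and Markov's inequality, outside an event of probability $Ce^{-4c_1n}$ the energies violating \eqref{eq: good} have Lebesgue measure at most $e^{-4c_1n}$.

Suppose this holds, and let $|E|\leq M_0$ be at distance at least $2e^{-c_1n}$ from $\spec H_{\Lambda_x}$. Some energy within $e^{-4c_1n}$ of $E$ satisfies \eqref{eq: good}, and the two resolvents differ in norm by at most $e^{-2c_1n}$. Thus, at the energy $E$,
\begin{equation}\label{eq: all energies}
\|G_{\Lambda_x}(x,x\pm n)\|\leq2e^{-cn}.
\end{equation}
The same reasoning applies to $y$. Moreover, $H_{\Lambda_x}$ and $H_{\Lambda_y}$ are independent, so we can apply Lemma~\ref{lmm: fixed energy} to $\Lambda_x$, with $\eps=c_1/3$, at each eigenvalue of $H_{\Lambda_y}$. This shows that the two spectra are at least $4e^{-c_1n}$ apart, outside an event of exponentially small probability. Altogether, with probability at least $1-Ce^{-cn}$, \emph{every} $|E|\leq M_0$ satisfies \eqref{eq: all energies} at $x$ or at $y$.

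On this event, let $\Lambda$ be a large interval and let $(\psi_i)$ be an orthonormal eigenbasis of $H_\Lambda$. Restricting the eigenvalue equation to $\Lambda_z$ shows that each $\psi_i$ satisfies
\[
\|\psi_i(z)\|\leq2e^{-cn}\big(\|\psi_i(z-n-1)\|+\|\psi_i(z+n+1)\|\big)
\]
for $z=x$ or for $z=y$. Since $\sum_i\|\psi_i(z)\|^2=W$ for every $z\in\Lambda$, Cauchy--Schwarz gives
\[
\left|\left\langle\delta_{(x,a)},e^{-itH_\Lambda}\delta_{(y,b)}\right\rangle\right|\leq\sum_i\|\psi_i(x)\|\,\|\psi_i(y)\|\leq8We^{-cn}.
\]
As $\Lambda\uparrow\ZZ$ we have $e^{-itH_\Lambda}\to e^{-itH}$ strongly, so the same bound holds for $H$ and all $t$. Off the event we use the bound $1$. This proves the estimate in Theorem~\ref{thm: localization}. Summing it over $(x,a)$ shows that almost surely every orbit $\{e^{-itH}\delta_{(y,b)}\}_{t\in\RR}$ is precompact, so the spectrum is pure point by the RAGE theorem. \qed

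\section{Further Directions}\label{sec: further}

Theorem~\ref{thm: gap}(b) treats the singular values one at a time. Our proof of Lemma~\ref{lmm: rigidity} relies on polynomials, so it does not reach irrational linear combinations of their logarithms. For constant schedules, the following is known \cite{BQ16}.

\begin{conj}
If every $\Gbar_\mu$ contains $\SL_d(\RR)$, then the covariance matrix of $(\log s_j(T_n))_{j<d}$ is at least $cnI_{d-1}$ for all large $n$.
\end{conj}

We used $\gamma>2$ to sum over scales in Lemma~\ref{lmm: blocks}. The i.i.d.\ theory suggests that slightly less should suffice.

\begin{conj}
The central limit theorem in Theorem~\ref{thm: clt} holds whenever $(\log\|g\|)^2$ is uniformly integrable over $\Kc$.
\end{conj}

Finally, our constants come from compactness and are not explicit. Effective versions of Lemmas~\ref{lmm: junction} and~\ref{lmm: rigidity} would bound the localization length in Theorem~\ref{thm: localization} in terms of $M$ and $\Sigma$.

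\end{document}
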